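\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\vol}{vol}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\K{\mathbb K}
\def\V{\mathbb V}
\def\cB{\mathcal B}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cM{\mathcal M}
\def\fF{\mathfrak F}
\def\ve{\varepsilon}
\def\s{\sigma}

\title{Cobordism of measured laminations and fillings of linear volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that an oriented lamination of bounded geometry and finite volume, with an atomless invariant transverse measure, is a boundary if and only if its Pontryagin numbers vanish. This determines the cobordism groups introduced by Berm\'udez, which were known in dimensions zero and one. We also show that the filling can be chosen with uniformly bounded geometry and with volume linear in the volume of the boundary. Thus the analogue of Gromov's linear null-cobordism conjecture holds for these laminations. The Appendix explains the role of the assumptions on the measure.
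\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

A foliation with an invariant transverse measure behaves in many respects like a closed manifold. Characteristic forms can be integrated along the leaves and averaged over the transversals. By Connes' theorem \cite{Co,MS} the resulting real numbers compute the indices of leafwise elliptic operators, in particular the tangential signature. For closed manifolds the characteristic numbers also have a geometric meaning, which was found by Thom \cite{Th}: up to torsion, the Pontryagin numbers are the only obstructions to being an oriented boundary.

Much less is known about the cobordism of laminations. Sullivan \cite{Su} showed that oriented one-dimensional solenoids bound, with no measure involved (see also \cite{Ve}). Berm\'udez \cite{Be} defined the oriented cobordism groups $\mathbf R\Omega_n^{SO}$ of measured laminations, which he calls compact random manifolds. He found that $\mathbf R\Omega_0^{SO}=\R$ and deduced $\mathbf R\Omega_1^{SO}=0$ from Fathi's theorem that the group of measure preserving transformations of an interval is simple \cite{Fa}. In higher dimensions he proved that the Pontryagin numbers are cobordism invariants and take all real values. This leaves open whether there are further invariants. Already in dimension two one has to decide whether the suspension of an arbitrary probability measure preserving action of a surface group is a boundary.

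There is also a quantitative form of the problem. Gromov \cite{Gr} conjectured that a null-cobordant closed manifold of bounded geometry and volume $V$ bounds a manifold of bounded geometry and volume $O(V)$. A polynomial bound is due to Chambers, Dotterrer, Manin and Weinberger \cite{CDMW}, and the appendix to their paper improves it to $O(V^{1+\ve})$. For recent linear bounds in a related PL bordism problem see \cite{Lim}.

In this paper we answer both questions for laminations whose transverse measure has no atoms. Theorem \ref{groups} states that
$$\mathbf R\Omega_n^{SO}\cong\Omega_n^{SO}\otimes\R$$
for all $n$, so that the Pontryagin numbers are complete invariants. Theorem \ref{linear} provides fillings of linear volume. Both follow from Theorem \ref{main}, in which an arbitrary family of laminations is filled with uniform bounds.

The main step is the acyclicity of all direct powers of the group of measure preserving transformations (Theorem \ref{acyclic}). As in the work of Segal \cite{Se2} and of de la Harpe and McDuff \cite{HM}, we let the group act on a contractible complex of flags. Their use of infinitely many disjoint copies is not available in a space of finite measure. Our flags are sequences of finite partitions, each of which comes with a random ordering of its atoms. The orderings force the stabilizer of a flag to act freely, and this leaves room for a commuting copy of the stabilizer. We can then apply the inductive argument of Mather \cite{Ma}, in the algebraic form given to it in \cite{BDH,Br}.

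From the group we pass to a chain complex of partially defined measure preserving maps (Prop.\ \ref{chains}). Here we use Segal's $\Gamma$-spaces \cite{Se1}, following the idea of Li's comparison between the homology of a groupoid and that of its full group \cite{Li}. The remaining step is geometric. It is the skeletal induction behind the bordism spectral sequence of Conner and Floyd \cite{CF}, carried out with uniform estimates.

As in \cite{Be}, our fillings are laminations with measurable transverse structure, even if the boundary is a foliated manifold. We do not prove Gromov's conjecture for closed manifolds. It corresponds to transverse measures with atoms, see Appendix \ref{app}.

\section{Homology of groups of measure preserving transformations}

Let $I$ be the unit interval with Lebesgue measure $\mu$, and let $\Aut(I)$ be the group of its measure preserving transformations modulo null sets. All groups are considered as discrete groups.

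\begin{theorem}\label{acyclic}
For every set $J$ the group $\Aut(I)^J$ is acyclic, that is, its integral homology vanishes in all positive degrees.
\end{theorem}

The proof needs some definitions and four lemmata.

Call a countable dense Boolean subalgebra $\cB$ of the measure algebra of $I$ \emph{divisible} if there is a $\Q$-subspace $\K\subset\R$ such that $\mu(\cB)\subset\K$ and such that every $A\in\cB$ contains elements of $\cB$ of each measure in $\K\cap[0,\mu(A)]$. (These are examples of good measures in the sense of Akin \cite{Ak}.) By density, the group $\Aut(\cB)$ of measure preserving automorphisms of $\cB$ is a subgroup of $\Aut(I)$.

Every countable subgroup $\Gamma\subset\Aut(I)$ preserves a divisible algebra. To see this, start with a countable dense subalgebra and repeat the following two operations infinitely often: pass to the $\Gamma$-invariant algebra generated by the sets obtained so far; adjoin to each set subsets of all smaller measures in the $\Q$-span of the measures obtained so far.

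Fix a divisible algebra $\cB$. A \emph{partition} is a finite partition of $I$ into nonzero elements of $\cB$, which we call atoms. It is \emph{reduced} if the distinct numbers among the measures of its atoms are linearly independent over $\Q$. We will use this in the following form:
\begin{equation}\label{even}
\parbox{0.84\textwidth}{If $P$ is reduced and $A$ is a union of atoms of $P$, then $\mu(A)$ determines how many atoms of each measure are contained in $A$.}
\end{equation}

\begin{lem}\label{reduced}
Every partition has a proper reduced refinement.
\end{lem}

\begin{proof}
Let $E\subset\K$ be the $\Q$-span of the measures $a_1,\dots,a_m$ of the atoms. The inclusion $E\to\R$ extends to a linear form $\ell$ on $E\otimes_\Q\R$, which is positive on the $a_i$. Choose a basis of $E\otimes_\Q\R$ on which $\ell$ is positive and with respect to which all $a_i$ have positive coordinates. These conditions are open, so we may take the basis in $E$. After dividing it by an integer, we get positive, rationally independent numbers $\beta_1,\dots,\beta_s\in E$ such that each $a_i$ is a combination of them with integer coefficients $\ge2$. Cut the atoms accordingly.
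\end{proof}

For a finite probability space $P$ let $\Ord(P)$ be the set of linear orderings of $P$, and set
$$P^+=P\times\Ord(P)\times\{1,\dots,|P|!\}\ ,$$
with the uniform probability measure on the last two factors. This construction is functorial for measure preserving bijections, which act trivially on the third factor. We write $P^{[0]}=P$ and $P^{[r]}=(P^{[r-1]})^+$. There are natural projections $P^{[r]}\to P^{[r-1]}$.

\begin{dfn}
An $r$-window $w$ consists of a reduced partition $P$, called its bottom, a refinement $Q$ of $P$, called its top, and a measure preserving bijection $P^{[r]}\to Q$ compatible with the projections to $P$. We write $w<w'$ if the bottom of $w'$ properly refines the top of $w$.

An $r$-flag is an infinite set of $r$-windows $w_1<w_2<\cdots$ whose bottoms generate $\cB$.
\end{dfn}

Flags exist by Lemma \ref{reduced}, and every infinite subset of a flag is a flag. The group $\Aut(\cB)$ acts on flags. The stabilizer of a flag fixes each of its windows, since the bottoms have different numbers of atoms.

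For $r\ge1$, an $r$-window with bottom $P$ identifies $P^+$ with a reduced partition between its bottom and its top. Hence it determines an $(r-1)$-window with bottom $P^+$ and the same top. In this way an $r$-flag $\cF$ determines an $(r-1)$-flag $\cF'$.

The \emph{type} of a window is the multiset of the measures of the atoms of its bottom. The type of a flag is the set of the types of its windows.

Now let $(\cB_j)_{j\in J}$ be divisible algebras and $G=\prod_j\Aut(\cB_j)$. Let $\fF_r$ be the product over $j$ of the sets of $r$-flags of $\cB_j$, ordered by inclusion in each factor. We denote its order complex by $|\fF_r|$.

\begin{lem}\label{contractible}
The spaces $|\fF_r|$ and $|\fF_r|/G$ are contractible.
\end{lem}

\begin{proof}
All operations are performed factor by factor, so we omit $j$. Let $\cF_1,\dots,\cF_m$ be flags. Choose windows from $\cF_1,\dots,\cF_m,\cF_1,\dots$ in cyclic order, each greater than the preceding one. This is possible because the bottoms of each $\cF_i$ generate $\cB$. We obtain a flag $\cF$ which meets each $\cF_i$ in an infinite set. The inclusions
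\begin{equation}\label{zigzag}
\cF_i\supset\cF_i\cap\cF\subset\cF
\end{equation}
connect the inclusion of the subposet $\{\cF_1,\dots,\cF_m\}$ to a constant map through comparable order preserving maps. Thus every finite subcomplex is null-homotopic in $|\fF_r|$, and $|\fF_r|$ is contractible.

Two flags of the same type are in the same orbit. Indeed, by \eqref{even} a measure preserving bijection between the tops of their $k$-th windows lifts to one between the bottoms of the next windows, and this in turn induces one between the tops of these windows. By induction we get an automorphism of $\cB$ which maps one flag to the other.

A subflag of a given flag is determined by its type. Therefore $|\fF_r|/G$ is the order complex of the poset of types of flags. Given finitely many types, represent them by flags $\cF_i$ and choose $\cF$ as above. The type of $\cF$ meets each given type in an infinite set, so the argument \eqref{zigzag} applies to the poset of types as well.
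\end{proof}

The next lemma is the reason for the definition of a window.

\begin{lem}\label{binate}
Let $r\ge1$ and $\cF\in\fF_r$, and let $K\subset K'$ be the stabilizers of $\cF$ and $\cF'$ in $G$. There are a homomorphism $\psi:K\to K'$ whose image commutes with $K$, and an element $d\in K'$, such that
$$d\,\psi(g)\,d^{-1}=g\,\psi(g)\qquad\text{for all }g\in K\ .$$
\end{lem}

\begin{proof}
It suffices to treat one factor. Consider the group
$$\cM=\langle\, K\times K,\ d\mid d(1,g)d^{-1}=(g,g)\text{ for }g\in K\,\rangle$$
and identify $K$ with $K\times1$. We have to extend the inclusion of $K$ to a homomorphism $\cM\to K'$. If $H$ is a finite quotient of $K$, then $\cM$ acts on the set $H\times H$: the subgroup $K\times K$ acts by left translations, and $d(u,v)=(vu,v)$.

Let $P_k$ and $Q_k$ be the bottom and the top of the $k$-th window of $\cF$, and let $Q_0$ be the trivial partition. Assume that the action of $K$ on $Q_{k-1}$ has been extended to a measure preserving action of $\cM$. Let $H$ be the image of $K$ in the symmetric group of $P_k$. The actions of $K$ on $Q_{k-1}$ and on $P_k^+$ factor through $H$. The action of $H$ on $P_k^+$ is free, because it is free on $\Ord(P_k)$.

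For $a,a'>0$ let $Q^a$ be the set of atoms of $Q_{k-1}$ of measure $a$. Let $Y$ be the set of atoms of $P_k^+$ which have measure $a'$ and lie over $Q^a$. By \eqref{even} all fibres of $Y\to Q^a$ have the same cardinality. This number is divisible by $(|P_k|!)^2$, so it is of the form $m|H|^2$. Consider the set
$$Y'=Q^a\times(H\times H)\times\{1,\dots,m\}$$
with the diagonal action of $\cM$, trivial on the last factor. Both $Y$ and $Y'$ are free $H$-sets over $Q^a$, with fibres of the same cardinality. Their fibres over a point of $Q^a$ are thus isomorphic as sets with an action of the stabilizer of that point. It follows that $Y\cong Y'$ as $H$-sets over $Q^a$. We use such an isomorphism to transport the action of $\cM$ to $Y$.

Doing this for all $a,a'$, we get a measure preserving action of $\cM$ on $P_k^+$ which extends that of $K$ and covers the action on $Q_{k-1}$. By functoriality it induces an action on $Q_k\cong(P_k^+)^{[r-1]}$, which again extends that of $K$. This completes the induction.

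Together these actions define a homomorphism $\cM\to\Aut(\cB)$. Its image fixes each window of $\cF'$ by construction.
\end{proof}

\begin{lem}\label{zero}
Let $\cF\in\fF_r$, and let $K_0\subset K_1\subset\dots\subset K_r$ be the stabilizers of $\cF,\cF',\cF'',\dots$. For coefficients in a field, the map $H_q(K_0)\to H_q(K_m)$ vanishes whenever $1\le q\le m\le r$.
\end{lem}

\begin{proof}
We use induction on $m$. Assume that the inclusion $\phi:K_0\to K_{m-1}$ induces zero in degrees $1,\dots,m-1$, and let $z\in H_m(K_0)$. By the K\"unneth formula, $(\phi,\phi):K_0\to K_{m-1}\times K_{m-1}$ maps $z$ to $\phi_*z\otimes1+1\otimes\phi_*z$.

Let $\iota:K_{m-1}\to K_m$ be the inclusion and let $\psi$ be as in Lemma \ref{binate}. Apply the homomorphism $(g,g')\mapsto g\psi(g')$. Its restriction to the diagonal is conjugate to $\psi$. Hence
$$\psi_*\phi_*z=\iota_*\phi_*z+\psi_*\phi_*z\ ,$$
so that $\iota_*\phi_*z=0$.
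\end{proof}

\begin{proof}[Proof of Theorem \ref{acyclic}]
A homology class of $\Aut(I)^J$ comes from a finitely generated subgroup, and therefore from a group $G=\prod_j\Aut(\cB_j)$ as above. By the universal coefficient theorem it is enough to prove that $H_n(G)=0$ for all $n\ge1$ and for coefficients in any field.

Since $|\fF_r|$ is contractible, there is a spectral sequence \cite[VII.7]{Bw}
$$E^1_{pq}(r)=\bigoplus_{\s}H_q(G_\s)\ \Longrightarrow\ H_{p+q}(G)\ ,$$
where $\s$ runs through representatives of the orbits of $p$-simplices. Here $G_\s$ is the stabilizer of the largest flag in $\s$. Let
$$0=F_{-1}(r)\subset F_0(r)\subset\dots\subset F_n(r)=H_n(G)$$
be the associated filtration. Lemma \ref{contractible} gives $E^2_{n0}(r)=H_n(|\fF_r|/G)=0$. Thus $F_{n-1}(r)=H_n(G)$.

The map $\cF\mapsto\cF'$ is equivariant and strictly order preserving. For $r\ge n$ its $n$-th iterate induces a morphism of spectral sequences $E(r)\to E(r-n)$, which is the identity on $H_*(G)$. By Lemma \ref{zero} this morphism vanishes in the rows $1\le q\le n$. Consequently $F_p(r)\subset F_{p-1}(r-n)$ for $0\le p<n$. We conclude that
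$$H_n(G)=F_{n-1}(n^2)\subset F_{-1}(0)=0\ .\qedhere$$
\end{proof}

\section{Chains of partial measure preserving maps}

In this section we derive the algebraic statement which will be used to construct cobordisms. We fix a set $J$ and write $\V$ for the vector space of bounded real functions on $J$. Let $X=[0,\infty)$ with Lebesgue measure.

A \emph{$p$-graph} is a family $A=(A_j)_{j\in J}$ of Borel subsets of $X^{p+1}$ with the following properties. The $p+1$ coordinate projections are injective on $A_j$. They induce the same measure on $A_j$. The total measure of $A_j$ is finite and bounded independently of $j$. Graphs are identified if they differ by a null set for each $j$, and set operations are performed for each $j$ separately. Intersections and differences of $p$-graphs are $p$-graphs.

Let $C_p$ be the abelian group of families of functions generated by the characteristic functions $1_A$ of $p$-graphs. If $d_i$ omits the $i$-th coordinate, summation over the fibres of the maps $d_i$ defines a differential
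$$\partial:C_p\to C_{p-1},\qquad\partial1_A=\sum_{i=0}^p(-1)^i1_{d_iA}\ .$$
The group $C_p$ is the directed union of the free abelian groups generated by finite sets of disjoint nonzero $p$-graphs. In particular it is torsion free. For an abelian group $\Omega$, the elements of $C_p\otimes\Omega$ are the families of Borel functions with values in a finite subset of $\Omega$ which are supported in a finite union of $p$-graphs.

Let $C^<_*\subset C_*$ be the subcomplex of functions supported on tuples $x_0<\dots<x_p$.

\begin{prop}\label{chains}
Let $\Omega$ be an abelian group. For $p>0$ every cycle in $C^<_p\otimes\Omega$ is the boundary of an element of $C^<_{p+1}\otimes\Omega$. The same is true for an element of $C^<_0\otimes\Omega$ whose integral in $\V\otimes\Omega$ vanishes.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{resolution}
H_p(C_*)=0\ \text{ for }p>0,\qquad H_0(C_*)\cong\V\ \text{ by integration.}
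\end{equation}

For a finite pointed set $S$ let $\cG(S)$ be the following groupoid. Its objects are the tuples $(A_s)_{s\in S\setminus\{*\}}$ of disjoint $0$-graphs. A morphism consists of measure preserving isomorphisms $(A_s)_j\to(A'_s)_j$ for all $s$ and $j$. A pointed map $S\to S'$ induces a functor: one takes unions over the fibres and discards the sets whose label is mapped to the base point.

Let $k\ge2$, and let $\Sigma$ be the $k$-fold smash power of the simplicial circle. We compute in two ways the homology of the bisimplicial set $Z_{pq}=N_p\cG(\Sigma_q)$, where $N$ denotes the nerve.

First fix $q$. Let $\V_+\subset\V$ be the monoid of nonnegative functions. Objects of $\cG(S)$ are classified up to isomorphism by their measures, which form an arbitrary element of $\V_+[S]:=\V_+^{S\setminus\{*\}}$. The automorphism groups are powers of $\Aut(I)$. By Theorem \ref{acyclic} the map $Z\to\V_+[\Sigma]$ is therefore a homology isomorphism. The target is the $k$-fold bar construction of $\V_+$. A cancellative commutative monoid has the same classifying space as its group of fractions, so this is an Eilenberg--MacLane space $K(\V,k)$. Since $\V$ is a vector space over $\Q$, we obtain
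\begin{equation}\label{first}
\tilde H_k(Z)=\V,\qquad\tilde H_m(Z)=0\ \text{ for }k<m<2k\ .
\end{equation}

Now fix $p$. An element of $N_p\cG(S)$ is a $p$-graph together with a Borel labelling of its points by $S\setminus\{*\}$. Given disjoint nonzero $p$-graphs $A_1,\dots,A_m$, consider the labelled graphs which are unions of some of the $A_i$ and have constant label on each of them. They form a simplicial subset of $Z_{p\bullet}$, and $Z_{p\bullet}$ is the directed union of these subsets.

Such a subset is the union of the coordinate subspaces $\Sigma^T\subset\Sigma^m$, taken over all $T\subset\{1,\dots,m\}$ for which $\bigcup_{i\in T}A_i$ is a graph. Its realization arises from a wedge of $m$ spheres $S^k$ by attaching cells of dimension at least $2k$, all of which are cells of the product. Below degree $2k$ its reduced homology is thus $\Z^m$, concentrated in degree $k$. Subdividing $A_i$ corresponds to a diagonal map, which sends the generator for $A_i$ to the sum of the generators for the pieces. Hence $\tilde H_k(Z_{p\bullet})=C_p$, and all other reduced homology groups below degree $2k$ vanish. The face maps in the variable $p$ induce $1_A\mapsto1_{d_iA}$.

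The spectral sequence of the bisimplicial set now gives $\tilde H_{k+p}(Z)\cong H_p(C_*)$ for $p<k$. For $p=0$ the class of $1_A$ corresponds to the measure of $A$. As $k$ is arbitrary, \eqref{first} implies \eqref{resolution}.

Thus $C_*$ is a flat resolution of the torsion free group $\V$. It follows that the homology of $C_*\otimes\Omega$ is $\V\otimes\Omega$, concentrated in degree zero. Finally, there is a chain retraction $C_*\to C^<_*$: it sorts a tuple with distinct entries and multiplies by the sign of the permutation, and it annihilates all other tuples. This proves the assertion.
\end{proof}

\section{Cobordism of measured laminations}

A \emph{lamination} of dimension $n$ is a standard Borel space $L$ which is partitioned into connected smooth $n$-manifolds, possibly with boundary, and is covered by countably many Borel foliation charts $U\times T$. Here $U$ is open in a half-space of $\R^n$ and $T$ is a standard Borel space. A \emph{transversal} is a Borel set which meets each leaf in a countable set. A \emph{transverse measure} $\Lambda$ is a $\s$-finite measure on the transversals which is invariant under Borel bijections that move each point within its leaf. Together with a Borel leafwise Riemannian metric it defines a volume measure on $L$. Null sets of leaves will be neglected.

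Let $b=(b_0,b_1,\dots)$ be a sequence of positive numbers. The geometry of $L$ is \emph{bounded by $b$} if the leaves are complete, the boundary has a product collar of width $1/b_0$, and the doubles of the leaves have injectivity radius at least $1/b_0$ and satisfy $|\nabla^kR|\le b_k$ for all $k$.

\begin{dfn}
A measured lamination is a lamination with an atomless transverse measure and a leafwise metric of bounded geometry and finite volume. It is closed if its boundary is empty. A bounded family is a family $(L_j)_{j\in J}$ of measured laminations of one dimension with a common bound $b$ for the geometry and with $\sup_j\vol(L_j)<\infty$.
\end{dfn}

Every compact foliated space \cite{MS} with an atomless invariant transverse Radon measure is an example. Normal coordinates around the points of a net show that measured laminations are the compact random manifolds of \cite{Be} with a finite atlas and atomless transversals. The last condition is also needed for the computation of $\mathbf R\Omega_0^{SO}$ in \cite{Be}, see the Appendix.

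A closed oriented bounded family \emph{bounds} if it is the boundary of an oriented bounded family, with the induced metric and transverse measure. Two families $L,L'$ are \emph{cobordant} if $L\sqcup-L'$ bounds. Gluing along collars shows that this is an equivalence relation.

From now on we omit the index $j$. The word \emph{uniform} refers to bounds which are independent of $j$ and of the point of $L_j$. A map is uniformly smooth if its derivatives of each order in normal coordinates are uniformly bounded. Two families are cobordant if they are related by a leafwise diffeomorphism which preserves orientation and transverse measure and is uniformly smooth along with its inverse: one interpolates between the metrics on a cylinder. So the choice of the metric plays no role in the definition of cobordism.

The \emph{Pontryagin numbers} of a closed oriented measured lamination are the integrals, with respect to $\Lambda$, of the monomials of degree $n$ in the leafwise Pontryagin forms. (For $n=0$ there is one such number, the signed total measure.) By Stokes' theorem they are cobordism invariants \cite[\S4]{Be}. For a bounded family they are elements of $\V$.

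\begin{theorem}\label{main}
A closed oriented bounded family of measured laminations bounds if and only if its Pontryagin numbers vanish.
\end{theorem}

We will map $L$ to a simplicial complex with vertices in $X$ and lower the dimension of this complex by surgery. Points, frames and finite orderings are always chosen in a Borel way. This is possible by the Lusin--Novikov theorem, applied to a transversal which is dense in every leaf. We also use that a Borel graph of degree at most $D$ has a Borel colouring with $D+1$ colours \cite{KST}.

The first lemma is a parametrized version of Cheeger's finiteness theorem \cite{Ch}.

\begin{lem}\label{finite}
Let $(F_\s)_{\s\in B}$ be a Borel family of closed oriented Riemannian manifolds of fixed dimension, not necessarily connected, with uniformly bounded geometry and volume. There are a partition of $B$ into finitely many Borel sets $B_l$, closed oriented manifolds $N_l$, and orientation preserving diffeomorphisms $F_\s\to N_l$ for $\s\in B_l$. These can be chosen Borel in $\s$, and uniformly smooth along with their inverses. The finite list of the $N_l$ depends only on the dimension and the bounds.
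\end{lem}

\begin{proof}
Choose in $F_\s$ an ordered net whose mesh is a fixed small fraction of the bound for the injectivity radius, and choose orthonormal frames at its points. The number of points is uniformly bounded. Let $u_i$ be the normal coordinates at the $i$-th point, and let $\chi$ be a fixed cut-off function which equals $1$ on a ball of twice the mesh. The functions $\chi(u_i)$ and $\chi(u_i)u_i$ embed $F_\s$ into a bounded region of a fixed Euclidean space. These embeddings are uniformly smooth and uniformly immersive, and their images have tubular neighbourhoods of uniform width.

By the Arzel\`a--Ascoli theorem the possible images form a precompact set of closed submanifolds in the $C^\infty$-topology. Hence there are finitely many submanifolds $N_l$ such that each image is a $C^1$-small normal graph over one of them. Take the first such $N_l$ and use the normal projection. Finally subdivide $B_l$ according to the orientation induced on $N_l$.
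\end{proof}

Let $L$ be a closed oriented bounded family of dimension $n$.

\begin{dfn}\label{pou}
A partition of unity of order $p$ on $L$ is a family of functions $f_x:L\to[0,1]$, $x\in X$, which is jointly Borel and has the following properties.
\begin{enumerate}
\item The $f_x$ are uniformly Lipschitz along the leaves and $\sum_xf_x=1$. At every point at most $p+1$ of them are nonzero.
\item Each set $\{f_x>0\}$ is covered by a uniformly bounded number of unit balls, possibly in different leaves. Each unit ball meets a uniformly bounded number of these sets.
\item The functions $f_x$ vanish for $x$ outside a $0$-graph.
\item If $A\subset X$ is Borel and $\tau:A\to L$ is a Borel injection with $f_x(\tau(x))>0$ for all $x\in A$, then $\tau$ carries Lebesgue measure to the measure $\Lambda$ on the transversal $\tau(A)$.
\end{enumerate}
\end{dfn}

Only the empty family has a partition of unity of order $-1$.

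\begin{lem}\label{exist}
The family $L$ has a partition of unity of some order.
\end{lem}

\begin{proof}
Choose a transversal $T$ which is $1$-separated and $2$-dense in every leaf. Its measure is at most a uniform multiple of $\vol(L)$. As there are no atoms, we can identify $T$ with an interval in $X$ in a measure preserving way. For $x\in T$ consider the function $\max(3-\mathrm{dist}(x,\cdot),0)$ on the leaf of $x$, extended by zero, and divide it by the sum of all these functions. Properties (1)--(3) follow from the bounds on geometry and volume. Property (4) is the invariance of $\Lambda$.
\end{proof}

Let $f$ be a partition of unity of order $p\ge0$. The nerve $Y$ of the sets $\{f_x>0\}$ is a locally finite simplicial complex of dimension at most $p$. The $f_x$ are the barycentric coordinates of a map $L\to Y$, which is proper for the leaf topology. For $\s=(x_0<\dots<x_p)$ let $U_\s$ be the set on which all $f_{x_i}$ are positive. These sets are pairwise disjoint, and
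$$f_\s=(f_{x_0},\dots,f_{x_p}):U_\s\to\operatorname{int}\Delta^p$$
is proper. We define
$$c_f(\s)\in\Omega^{SO}_{n-p}$$
as the class of a regular fibre $F_\s$ of a smooth approximation of $f_\s$. The fibre is oriented so that $\Delta^p\times F_\s$ has the orientation of $L$. This class is invariant under proper homotopies of $L\to Y$. For $p>n$ the regular fibres are empty and the group is zero.

\begin{lem}\label{cycle}
The function $c_f$ is a cycle in $C_p^<\otimes\Omega^{SO}_{n-p}$.

Moreover, without changing $c_f$ one can replace $f$ by a uniformly smooth partition of unity of order $p$ for which there are finitely many disjoint $p$-graphs $B_l$, closed discs $D_l\subset\operatorname{int}\Delta^p$ and closed oriented manifolds $N_l$, possibly empty, with the following properties. The union of the $B_l$ is the set of all $\s$ with $U_\s\ne\emptyset$. For $\s\in B_l$ there is an oriented trivialization
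\begin{equation}\label{triv}
f_\s^{-1}(D_l)\cong D_l\times N_l
\end{equation}
over $D_l$, which extends over a larger disc depending only on $l$. These trivializations are Borel in $\s$ and uniformly smooth along with their inverses, and they identify $\Lambda$ with the measure of $B_l$.
\end{lem}

\begin{proof}
Mollify the functions $\max(f_x-\frac1{2p+2},0)$ at a sufficiently small uniform scale and divide them by their sum. The new functions are uniformly smooth, and they vanish wherever the old ones do. The linear homotopy between the two maps to $Y$ is proper, so $c_f$ is unchanged. We keep the notation $f$.

Join two tuples $\s$ with $U_\s\ne\emptyset$ if they have a common entry. By (2) this defines a Borel graph of uniformly bounded degree, and we colour it with finitely many colours. The coordinate projections are injective on each colour class. Choose points $z(\s)\in U_\s$. By (4), each of the maps $x_i\mapsto z(\s)$ is measure preserving on a colour class. Together with (3) this shows that the colour classes are $p$-graphs, and that their measure agrees with $\Lambda$.

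Next we choose regular values. For each $\s$, cover the closure of $U_\s$ by a fixed number of small balls. In normal coordinates on the balls of twice the radius, the maps $(f_{x_0},\dots,f_{x_p})$ form a precompact set in $C^\infty$. Every map in the closure of this set takes values in $\operatorname{int}\Delta^p$ wherever all its components are positive, and by Sard's theorem it has a regular value $y\in\operatorname{int}\Delta^p$. For some $\ve>0$, all nearby maps then have the following property on the closed smaller balls: over the $\ve$-disc around $y$, the differential has a right inverse of norm at most $1/\ve$. By compactness finitely many pairs $(y,\ve)$ suffice for all $\s$. Assign to each $\s$ the first suitable pair.

By the implicit function theorem the fibres $F_\s=f_\s^{-1}(y)$ have uniformly bounded geometry and volume. Lifting the radii of the disc orthogonally to the fibres trivializes $f_\s$ over the disc of radius $\ve/2$, with uniform bounds. We take the discs of radius $\ve/4$ as the $D_l$ and apply Lemma \ref{finite} to the $F_\s$. This gives \eqref{triv}, and it shows that
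$$c_f=\sum_l1_{B_l}\otimes[N_l]\in C^<_p\otimes\Omega^{SO}_{n-p}\ .$$

Finally, let $\rho$ be a $(p-1)$-simplex of $Y$, and let $Y_\rho$ be the one-point compactification of its open star. This is a finite complex consisting of a sphere $S^{p-1}$ and one $p$-cell for each $\s\supset\rho$. Since $L$ has no boundary, the proper map $L\to Y$ defines a class in $\tilde\Omega^{SO}_n(Y_\rho)$. In the exact sequence
$$\tilde\Omega^{SO}_n(Y_\rho)\to\bigoplus_{\s\supset\rho}\Omega^{SO}_{n-p}\to\tilde\Omega^{SO}_{n-1}(S^{p-1})=\Omega^{SO}_{n-p}$$
this class maps to $(c_f(\s))_{\s\supset\rho}$, and the second arrow is the sum with the incidence signs. Hence $(\partial c_f)(\rho)=0$.
\end{proof}

\begin{lem}\label{surgery}
Let $p\ge0$, and assume that $L$ has a partition of unity $f$ of order $p$ such that $c_f$ is a boundary in $C^<_*\otimes\Omega^{SO}_{n-p}$. Then $L$ is cobordant to a bounded family with a partition of unity of order $p-1$.
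\end{lem}

\begin{proof}
Write $c_f=\partial e$ with $e=\sum_m1_{E_m}\otimes[M_m]$, where the $E_m$ are finitely many $(p+1)$-graphs of increasing tuples. Identify $\partial\Delta^{p+1}$ with a round sphere by radial projection and set
$$L'=\coprod_m\partial\Delta^{p+1}\times M_m\times E_m\ ,$$
with $E_m$ as transversal. This family bounds $\coprod_mD^{p+1}\times M_m\times E_m$.

Over the point $(x_0,\dots,x_{p+1})\in E_m$ define $f'_{x_i}$ as the $i$-th barycentric coordinate, and let all other $f'_x$ vanish. This is a partition of unity of order $p$ on $L'$ with $c_{f'}=\partial e$. The functions $f_x$ and $f'_x$ combine to a partition of unity on $L\sqcup-L'$ whose cycle is zero. We may therefore assume from the beginning that $c_f=0$.

Choose $f$, $B_l$, $D_l$, $N_l$ as in Lemma \ref{cycle}, omitting null graphs. Now $[N_l]=0$, so there are compact oriented manifolds $W_l$ with $\partial W_l=N_l$. Using \eqref{triv}, attach
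$$\coprod_lD_l\times W_l\times B_l$$
to $L\times[0,1]$ along the disjoint subsets $D_l\times N_l\times B_l$ of $L\times\{1\}$, and round the corners. The transverse measures agree on these subsets. Hence the result $W$ is an oriented lamination with an atomless transverse measure.

There are only finitely many models $D_l\times W_l$, and the attaching maps are uniformly smooth along with their inverses. Interpolating in collars between the product metric of $L\times[0,1]$ and fixed metrics on the models, we get a metric of uniformly bounded geometry which is a product near the boundary. The volume is uniformly bounded because the $B_l$ are graphs. Thus $W$ is a cobordism from $L$ to the bounded family
$$L''=\Bigl(L\setminus\coprod_l\operatorname{int}D_l\times N_l\times B_l\Bigr)\cup\coprod_l\partial D_l\times W_l\times B_l\ .$$
If $p=0$, then $L''$ is empty and we are done.

For $p>0$ extend the map to $Y$ over $\partial D_l\times W_l\times\{\s\}$ by the projection to $\partial D_l$ in the simplex $\s$. The resulting map $L''\to Y$ avoids the interior of the chosen disc in each $p$-simplex. Compose it with the radial projections from the centres of these discs onto the $(p-1)$-skeleton, and let $f''_x$ be the barycentric coordinates of the composition.

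We check Definition \ref{pou}. At most $p$ of the $f''_x$ are nonzero at any point. They are uniformly Lipschitz, since only finitely many discs occur. The set $\{f''_x>0\}$ is contained in the union of the remaining part of $\{f_x>0\}$ and of the boundedly many pieces $\partial D_l\times W_l\times\{\s\}$ with $x\in\s$. This gives (2) and (3). For (4), split $A$ according to whether $\tau(x)$ lies in the remaining part of $L$ or in one of the new pieces. In the first case we use (4) for $f$. In the second case we use that the coordinate projections of $B_l$ preserve the measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that the Pontryagin numbers of $L$ vanish. By Lemma \ref{exist} there is a partition of unity $f$ of some order $p$. If $p>0$, then $c_f$ is a boundary by Lemma \ref{cycle} and Prop.\ \ref{chains}, and Lemma \ref{surgery} lowers the order. After finitely many cobordisms, which do not change the Pontryagin numbers, we have $p=0$.

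In this case Lemma \ref{cycle} identifies $L$ with $\coprod_lN_l\times B_l$. If $v_l\in\V$ is the measure of $B_l$, the integral of $c_f$ is
$$\sum_lv_l\otimes[N_l]\in\V\otimes\Omega_n^{SO}\ .$$
By Thom's theorem \cite{Th}, the Pontryagin numbers form a basis of the dual space of $\Omega_n^{SO}\otimes\Q$. Their values on this element are the Pontryagin numbers of $L$. As $\V$ is a vector space over $\Q$, the element is zero. So $c_f$ is a boundary by Prop.\ \ref{chains}, and Lemma \ref{surgery} shows that $L$ is cobordant to the empty family.

The converse is the cobordism invariance of the Pontryagin numbers.
\end{proof}

The same proof applies without orientations. Since the unoriented cobordism groups are torsion groups, the condition in degree zero is then empty. Hence every closed bounded family bounds if no orientation is required.

\section{The cobordism groups and the volume of fillings}

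We now specialize Theorem \ref{main} in two ways. First let $J$ be a point. The cobordism classes of closed oriented measured laminations of dimension $n$ form the group $\mathbf R\Omega_n^{SO}$ under disjoint union.

\begin{theorem}\label{groups}
If $n$ is not divisible by $4$, then $\mathbf R\Omega_n^{SO}=0$. If $n=4k$, the Pontryagin numbers define an isomorphism
$$\mathbf R\Omega_{4k}^{SO}\to\R^{\pi(k)}\ ,$$
where $\pi(k)$ is the number of partitions of $k$. Thus $\mathbf R\Omega_n^{SO}\cong\Omega_n^{SO}\otimes\R$ for all $n$.
\end{theorem}

\begin{proof}
The vanishing and the injectivity are contained in Theorem \ref{main}. Surjectivity was shown in \cite{Be}. It follows from Thom's theorem, because the Pontryagin numbers of the lamination $N\times[0,t]$, with leaves $N\times\{x\}$, are $t$ times those of $N$.
\end{proof}

Next we take for $J$ the set of all laminations under consideration.

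\begin{theorem}\label{linear}
For every $n$ and every bound $b$ there are a bound $b'$ and a constant $C$ with the following property. Let $L$ be a closed oriented measured lamination of dimension $n$ with geometry bounded by $b$ and with vanishing Pontryagin numbers. Then $L$ is the boundary of an oriented measured lamination $W$ with geometry bounded by $b'$ and
$$\vol(W)\le C\vol(L)\ .$$
\end{theorem}

\begin{proof}
Multiplying the transverse measure by a positive constant rescales the volumes of a lamination and of its boundary by that constant, and it does not affect the geometry. So it suffices to treat laminations of volume one. Their isomorphism classes form a set $J$, and representatives of these classes form a bounded family. By Theorem \ref{main} it bounds a bounded family $(W_j)_{j\in J}$. Let $b'$ be a common bound for the geometry of the $W_j$, and let $C=\sup_j\vol(W_j)$.
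\end{proof}

For example, let $M$ be a closed connected oriented Riemannian manifold, and let $\pi_1(M)$ act on $I$ by measure preserving transformations. The suspension $(\tilde M\times I)/\pi_1(M)$ has the same Pontryagin numbers as $M$. It is therefore cobordant to the trivial lamination $M\times I$. The cobordism can be chosen with volume at most $2C\vol(M)$, and neither $C$ nor the bound for its geometry depends on the action.

\appendix

\section{On the assumptions on the transverse measure}\label{app}

Without an invariant measure there are no obstructions at all. Let $S$ be the compact one-dimensional foliated space which consists of a circle and a half-line spiralling towards it. Its boundary is a single point. For any compact foliated space $L$ without boundary, $L\times S$ is thus a compact foliated space with boundary $L$. If the transversals of $L$ are Cantor sets, so are those of $L\times S$. A nonzero transverse measure on $L$ does not extend to an invariant one of finite volume on $L\times S$, since the half-line has infinite length.

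If, on the other hand, atoms are admitted, there are more obstructions than in Theorem \ref{groups}.

\begin{prop}
Let $M$ be a closed oriented Riemannian manifold with the counting measure as transverse measure. Assume that $M$ bounds an oriented lamination $W$ of finite volume with geometry bounded by $b'$, where the transverse measure may have atoms. Then $M$ bounds a compact oriented manifold with geometry bounded by $b'$ and volume at most $\vol(W)$.
\end{prop}

\begin{proof}
Let $W_0$ be the union of the finitely many leaves of $W$ which meet $M$. By invariance each point of $W_0$ is an atom of mass one. Hence the Riemannian volume of $W_0$ is at most $\vol(W)$. A complete manifold of bounded geometry and finite volume is compact, and $\partial W_0=M$.
\end{proof}

Thus the torsion of $\Omega_n^{SO}$ survives in the presence of atoms, and the linear estimate for null-cobordant manifolds with counting measure is Gromov's original conjecture. Our method does not reach this case. Lemma \ref{contractible} depends on interlacing infinite sequences of finer and finer partitions, and a finite transversal has no such sequences.

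\end{document}
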